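# Hölder continuity of the gradient for the complex Monge–Ampère equation with rough density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(\omega_0+dd^c\varphi)^n=e^F\omega_0^n$ on a closed Kähler manifold. Guo, Phong and Tong bounded $|\nabla\varphi|$ in terms of $\sup F$ and $\int|\nabla F|^{2n}e^{2F}$. We show that this integral alone bounds $\varphi$ in $C^{1,\alpha}$ for every $\alpha<1/n$, and that $1/n$ cannot be increased. More generally, if $e^{F/n}$ has $s$ derivatives in $L^p$, we find the optimal Hölder threshold $s+2/n-2/p$, whenever this is less than $2$. On surfaces, a bound for $\|F\|_{L^\infty}$ alone gives a $C^{1,\alpha}$ estimate. In every higher dimension it does not even give a gradient estimate. This answers a question of Chen–He and Chen–Cheng.

## 1. Introduction

Let $(X,\omega_0)$ be a connected compact Kähler manifold without boundary, of dimension $n\ge2$, and put $dd^c=\sqrt{-1}\,\partial\bar\partial$. We study $\omega_0$-plurisubharmonic solutions of

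$$(\omega_0+dd^c\varphi)^n=f\,\omega_0^n,\qquad \sup_X\varphi=0, \tag{1}$$

where $f\ge0$ and $\int_X f\omega_0^n=\int_X\omega_0^n$. When $f>0$ we write $f=e^F$.

### Known results

The gradient estimates of Błocki [B] and Phong–Sturm [PS] use a pointwise bound on the first derivatives of the right-hand side. Chen–He [CH] obtained gradient and Laplacian bounds for $F\in W^{1,p}$, $p>2n$. Guo–Phong–Tong [GPT1] bounded the gradient in terms of $\sup F$ and $\int_X|\nabla F|^{2n}e^{2F}\omega_0^n$, which allows $f$ to degenerate. The best later results known to us are the following.

* Guo–Phong–Sturm [GPS] obtained a gradient bound from $\int_X|\nabla F|^pe^F\omega_0^n$ with $p>n$. Liu [L] reached $p=n$ with an additional logarithmic weight.
* Chen–Cheng [CC2] obtained a gradient bound when the modulus of continuity $\varpi$ of $F$ satisfies $\int_0^1\varpi(r)^2\,dr/r<\infty$. For merely continuous $F$, and for bounded $F$ when $n=2$, they bounded $\nabla\varphi$ in $L^q$ for all finite $q$. In the latter case they also proved exponential integrability.
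* Following [CH], Conjecture 1.1 of [CC2] asks whether bounded $F$ gives a $C^{1,\alpha}$ estimate, and whether $F\in C^\alpha$ gives a $C^{2,\alpha}$ estimate. Li–Wang–Zheng [LWZ] recently proved the second statement.
* For $f\in L^q$, Hu–Zhou [HZ] proved a Hölder estimate for every exponent below the optimal threshold $\frac2n(1-\frac1q)$. They report that McCleerey announced the same result.

### New results

For $\gamma\in(0,2)\setminus\{1\}$, let $C^\gamma$ denote $C^{0,\gamma}$ or $C^{1,\gamma-1}$, as appropriate. Put $N^0_p=L^p(X)$. For $0<s<2$, let

$$N^s_p=B^s_{p,\infty}(X)=(L^p,W^{2,p})_{s/2,\infty}$$

be the Nikol'skii–Besov space. It contains $W^{s,p}$, and $N^s_\infty=C^s$ for $s\ne0,1$.

**Theorem 1.** *There are constants $c_n\in(0,1)$ and $\eta_0(n,\gamma)>0$ with the following property. Let $0\le s<2$ and $n<p\le\infty$, and set*

$$\gamma_*=s+\frac2n-\frac2p .$$

*Suppose that $f=e^Gg^n$, where $g\ge0$ and, for some $\varrho>0$,*

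$$\|G\|_{L^\infty}+\|g\|_{N^s_p}\le K,\qquad |G(x)-G(y)|\le\eta\ \text{ whenever } d(x,y)<\varrho .$$

*Let $\gamma\in(0,2)\setminus\{1\}$ satisfy $\gamma<\gamma_*$; equality is allowed if $p=\infty$. Assume that either*

$$\text{(a)}\quad \gamma\le\frac2n+c_ne^{-\eta/(n-1)},\qquad\text{or}\qquad\text{(b)}\quad \eta\le\eta_0(n,\gamma).$$

*Then the continuous solution of (1) satisfies*

$$\|\varphi\|_{C^\gamma(X)}\le C(X,\omega_0,s,p,\gamma,K,\eta,\varrho).$$

Taking $g=1$ or $G=0$ gives the following statements.

**Corollary 2.**

1. *If $n=2$ and $\operatorname{osc}_XF\le\eta$, then $\|\varphi\|_{C^{1,\alpha}}\le C(X,\omega_0,\eta)$ with $\alpha=c_2e^{-\eta}$.*
2. *If $F$ is continuous, then $\varphi\in C^{1,\alpha}$ for every $\alpha<1$. The bound depends on $F$ only through its modulus of continuity.*
3. *If $p>n$, a bound for $\|\nabla f^{1/n}\|_{L^p}$ gives a $C^{1,\alpha}$ bound for every $\alpha<2/n-2/p$. In particular, a bound for $\int_X|\nabla F|^{2n}e^{2F}\omega_0^n$ gives a $C^{1,\alpha}$ bound for every $\alpha<1/n$.*
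4. *A bound for $f^{1/n}$ in $N^s_p$, $p>n$, gives a $C^{1,\alpha}$ bound for some $\alpha>0$ as soon as $s>1-2/n+2/p$. If $f^{1/n}\in C^s$ with $1-2/n<s<1$, then $\varphi\in C^{1,\,s-1+2/n}$.*

In (2), $\|F\|_{L^\infty}$ is controlled because $F$ vanishes somewhere. In (3), the $L^n$ norm of $f^{1/n}$ is fixed, so the Poincaré inequality controls its $W^{1,p}$ norm.

Part (3) strengthens the conclusion of [GPT1] and removes its dependence on $\sup F$. Part (4) shows that, for $p=2n$, any number of derivatives greater than $1-1/n$ suffices.

For a fixed background metric, (3) also strengthens the gradient estimate of [GPS]. Indeed, a bound for $\int|\nabla F|^pe^F$ bounds $f$ in some $L^{1+\delta}$ by the Sobolev inequality. If $p>n$, Hölder's inequality then bounds $\nabla f^{1/n}$ in $L^q$ for $q>n$ close to $n$. The case $s=0$, $G=0$ of Theorem 1 recovers the estimate of [HZ].

**Theorem 3 (sharpness).** *The following hold on every $(X,\omega_0)$.*

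1. *If $\gamma_*<\gamma<2$ and $\gamma\neq1$, there is a density with $f^{1/n}\in N^s_p$ and $\varphi\notin C^\gamma$. When $s=1$ one can take $f^{1/n}\in W^{1,p}$.*
2. *For every $\eta>0$ there is a bounded $F$, with $|F(x)-F(y)|\le\eta$ for all sufficiently close $x,y$, such that $\varphi\notin C^\gamma$ for $\gamma\ge 2/n+2e^{-\eta/(n+1)}$. In particular, if $n\ge3$, there is a bounded $F$ for which $\varphi$ is not Lipschitz.*

*In both cases the corresponding a priori estimates for smooth positive densities fail.*

Thus the first part of the Chen–Cheng conjecture is true for $n=2$ and false for every $n\ge3$. For $n=2$, the exponent $\alpha$ must decay exponentially in $\eta$.

We do not treat manifolds with boundary, which [GPT1] allows. Liu's logarithmic borderline case is not contained in Theorem 1.

### Method

We apply the maximum principle to a weighted sum, over many scales, of the differences between ball averages of a local potential and the potential itself. At a maximum, the complex Hessian essentially dominates a convex combination of its own averages. If the maximum were large, these averages would differ too much for this to be compatible with the equation.

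Several ingredients are borrowed. Averages as a substitute for the Laplacian go back to Bedford–Taylor [BT]. Treating the radius as the modulus of a complex variable is an idea of Kiselman [Ki] and Demailly [D]. The weight $e^{-B\varphi}$ is that of Yau's Laplacian estimate [Y]. The use of an auxiliary Monge–Ampère equation comes from [CC1, GPT2].

## 2. Preliminaries

We use two known theorems.

* **(Y)** If $f$ is smooth and positive, (1) has a smooth solution with $\omega_0+dd^c\varphi>0$ [Y].
* **(K)** If $f\in L^q$ with $q>1$, (1) has a unique continuous solution. It satisfies $\|\varphi\|_{C^{0,\varepsilon}}\le C$, where $\varepsilon\in(0,1)$ and $C$ depend only on $X,\omega_0,q$ and an upper bound for $\|f\|_{L^q}$ [K1, K2, DD+].

Let $\mathbb B_r$ be the ball of radius $r$ about $0\in\mathbb C^n$. Fix finitely many holomorphic charts, indexed by $i$, whose images contain $\overline{\mathbb B}_4$ and whose unit balls cover $X$. In the $i$-th chart write $\omega_0=dd^c\rho_i$ and $u_i=\rho_i+\varphi$. We write $Hu$ for the complex Hessian and $\Delta u=\operatorname{tr}Hu$. Equation (1) becomes

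$$\det Hu_i=e^Gg^n\det H\rho_i. \tag{2}$$

Interpolation between $L^p$ and $W^{2,p}$ gives, in each chart,

$$\|g(\cdot+h)+g(\cdot-h)-2g\|_{L^p(\mathbb B_3)}\le C\|g\|_{N^s_p}|h|^s\qquad(|h|<1). \tag{3}$$

### Reduction to smooth data

Let $S_\delta$ be the operator obtained by mollifying in each chart with a nonnegative kernel and summing with a partition of unity. These operators are uniformly bounded on $L^p$ and $W^{2,p}$, hence on $N^s_p$.

Put $g_\delta=S_\delta g+\delta$ and $G_\delta=S_\delta G+c_\delta$, where the constants $c_\delta\to0$ normalize the total mass. Each value of $S_\delta G$ is an average of nearby values of $G$. So for small $\delta$, $G_\delta$ satisfies the oscillation hypothesis with the same $\eta$ and with $\varrho/2$. Moreover, $e^{G_\delta}g_\delta^n\to f$ in $L^1$, with a uniform $L^{p/n}$ bound.

By (K) and the continuity of the Monge–Ampère operator under uniform limits [BT], the corresponding solutions converge uniformly to $\varphi$. Uniform $C^\gamma$ bounds, and uniform Lipschitz bounds, pass to this limit.

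Until the end of Section 5 we therefore assume that $G,g,\varphi$ are smooth and that $g>0$. The letter $C$ denotes constants depending only on the *data* $X,\omega_0,s,p,\gamma,K,\eta,\varrho$.

### Ball averages

Let $M_rh(x)$ be the average of $h$ over the Euclidean ball of radius $r$ about $x$. For a smooth plurisubharmonic function $u$ on $\mathbb B_4$, $x\in\overline{\mathbb B}_2$ and $0<r\le1$, set

$$w(x,r)=M_ru(x)-u(x),\qquad \nu(x,r)=r^2M_r(\Delta u)(x).$$

By Lelong's monotonicity theorem, $\nu$ is nondecreasing in $r$. By the divergence theorem, the spherical mean of $u$ has derivative $2\nu/(nr)$. Integrating, and suppressing $x$, we get

$$w(r)=\frac2n\int_0^r\Big(1-\frac{t^{2n}}{r^{2n}}\Big)\nu(t)\,\frac{dt}t. \tag{4}$$

Hence $0\le rw'(r)\le\frac2n\nu(r)$ and $w(2r)\ge\frac2n(\log2-\frac1{2n})\nu(r)$. In particular, for $r\le1/2$,

$$0\le w(r)-w(r/2)\le\nu(r)\le2n\,w(2r). \tag{5}$$

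Write $w_i,\nu_i$ for these functions when $u=u_i$. Suppose that $x$ lies in $\overline{\mathbb B}_2$ in two charts $i,i'$. The two Euclidean metrics are uniformly equivalent near $x$, and $dd^cu_i=dd^cu_{i'}\ge0$. Therefore $\nu_i(x,t)\le C\nu_{i'}(x,Ct)$ for small $t$, with $C$ depending only on the atlas. By (4), there is $C_0\ge2$, depending only on the atlas, such that

$$w_i(x,r)\le C_0\,w_{i'}(x,C_0r)\qquad(r\le1/C_0). \tag{6}$$

**Lemma 4.** *Let $\gamma\in(0,2)\setminus\{1\}$. If $w(x,r)\le C_1r^\gamma$ on $\overline{\mathbb B}_2\times(0,1]$, then*

$$\|u\|_{C^\gamma(\mathbb B_1)}\le C(n,\gamma)\big(C_1+\|u\|_{L^\infty(\mathbb B_2)}\big).$$

*Proof.* By (5), the positive measure $\mathbf 1_{\mathbb B_2}\Delta u$ gives mass at most $CC_1t^{2n-2+\gamma}$ to every ball of radius $t$. Its Newtonian potential $\Phi$ is thus bounded by $CC_1$, and $u-\Phi$ is harmonic in $\mathbb B_2$.

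Let $l$ be the integer part of $\gamma$, and let $\delta=|x-y|$. Splitting the potential at distance $2\delta$ from $x$ gives

$$|D^l\Phi(x)-D^l\Phi(y)|\le CC_1\Big(\int_0^{3\delta}t^{\gamma-l}\frac{dt}t+\delta\int_\delta^\infty t^{\gamma-l-1}\frac{dt}t\Big)\le CC_1\delta^{\gamma-l}.$$

Interior estimates for $u-\Phi$ finish the proof. ∎

The next lemma allows the radius to depend on the point.

**Lemma 5.** *Let $\sigma$ be a smooth real function near $x$, and let $t=e^{\sigma(x)}<1$. For $\zeta\in\mathbb B_1$, define the complex linear map $J_\zeta\xi=\xi+2t\,\partial\sigma_x(\xi)\,\zeta$. At $y=x$,*

$$H_y\big[M_{e^{\sigma(y)}}u(y)\big]=\operatorname*{avg}_{|\zeta|<1}J_\zeta^*\,Hu(x+t\zeta)\,J_\zeta+\big(t\partial_tM_tu(x)\big)H\sigma(x).$$

*Proof.* Put $h(y)=2\partial\sigma_x(y-x)$. Then $\sigma=\sigma(x)+\operatorname{Re}h+R$, where $R=O(|y-x|^2)$ and $HR=H\sigma$. The remainder $R$ contributes the last term. By rotation invariance,

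$$M_{te^{\operatorname{Re}h(y)}}u(y)=\operatorname*{avg}_{|\zeta|<1}u\big(y+te^{h(y)}\zeta\big).$$

The map $y\mapsto y+te^{h(y)}\zeta$ is holomorphic, with differential $J_\zeta$ at $x$. This gives the first term. ∎

## 3. A matrix lemma

Given $\beta>\gamma$ and an integer $L\ge1$, put

$$\mu_k=\frac{2^{-\beta k}}{\sum_{j=0}^L2^{-\beta j}}\quad(0\le k\le L),\qquad \vartheta=(1-2^{-\gamma})(1-2^{\gamma-\beta}).$$

**Lemma 6.** *The constants $c_n$ and $\eta_0(n,\gamma)$ can be chosen so that the following holds. If (a) or (b) is satisfied, there are $\Lambda>e^\eta$, $\beta>\gamma$ and $L\ge1$, depending only on $n,\gamma,\eta$, such that no positive definite Hermitian $n\times n$ matrices $A_0,\dots,A_L$ satisfy both*

$$\sum_{k=0}^L2^{(2-\beta)k}\operatorname{tr}A_k\le\frac{9n}{\vartheta}\operatorname{tr}A_0 \tag{I}$$

*and*

$$\det\Big(\sum_{k=0}^L\mu_kA_k\Big)\le\Lambda\min_{0\le k\le L}\det A_k. \tag{II}$$

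*Proof.* Suppose that (I) and (II) hold. Write $t_k=\operatorname{tr}A_k$ and $d=\min_k\det A_k$.

*Case (a).* Take $\Lambda=2e^\eta$. Let $\xi$ be a unit eigenvector for the largest eigenvalue of $A_0$, so that $A_0\ge(t_0/n)\xi\xi^*$. Let a prime denote the restriction of a Hermitian form to $\xi^\perp$. Fischer's inequality gives $\det A_k'\ge d/t_k$.

Put $S=\sum_{k=1}^L2^{-\beta k}A_k$. By (II) and Minkowski's determinant inequality on $\xi^\perp$,

$$\Lambda d\ge\mu_0^n\det(A_0+S)\ge\mu_0^n\frac{t_0}n\det S'\ge\mu_0^n\frac{t_0d}n\Big(\sum_{k=1}^L2^{-\beta k}t_k^{-1/(n-1)}\Big)^{n-1}.$$

Combining this with Hölder's inequality, (I) and $\mu_0\ge1-2^{-\gamma}$, we obtain

$$\begin{aligned}\Big(\sum_{k=1}^L2^{(2/n-\beta)k}\Big)^n&\le\Big(\sum_{k=1}^L2^{(2-\beta)k}t_k\Big)\Big(\sum_{k=1}^L2^{-\beta k}t_k^{-1/(n-1)}\Big)^{n-1}\\&\le\frac{18n^2e^\eta}{(1-2^{-\gamma})^{n+1}(1-2^{\gamma-\beta})}.\end{aligned} \tag{7}$$

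If $\gamma<2/n$, take $\beta=2/n$. The left side is then $L^n$, so (7) fails for large $L$.

Otherwise $2/n\le\gamma\le2/n+\alpha$, where $\alpha=c_ne^{-\eta/(n-1)}<1$. Take $\beta=2/n+2\alpha$ and $L=\lceil1/\alpha\rceil$. Each summand on the left of (7) is at least $1/16$, and $1-2^{\gamma-\beta}\ge\alpha/2$. Thus

$$(16\alpha)^{-n}\le C(n)e^\eta/\alpha .$$

This says that $c_n^{-(n-1)}\le16^nC(n)$, which is false if $c_n$ is small.

*Case (b).* Take $\beta=2$ and $L=\lceil36n/\vartheta\rceil$. Set $\log\Lambda=\mu_L/6$ and $\eta_0=\mu_L/7$.

Let $A=\sum\mu_kA_k$, and let $\lambda_{k1},\dots,\lambda_{kn}$ be the eigenvalues of $A^{-1}A_k$. Since $\sum_{k,j}\mu_k\lambda_{kj}=n$, (II) gives

$$\sum_{k,j}\mu_k(\lambda_{kj}-1-\log\lambda_{kj})=\sum_k\mu_k\log\frac{\det A}{\det A_k}\le\frac{\mu_L}6 .$$

The function $\lambda-1-\log\lambda$ is nonnegative and exceeds $1/6$ outside $[1/2,2]$. Since $\mu_k\ge\mu_L$, it follows that $A/2\le A_k\le2A$ for all $k$. Hence $t_k\ge t_0/4$, and $\sum_kt_k\ge(L+1)t_0/4>9nt_0/\vartheta$. This contradicts (I). ∎

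## 4. An auxiliary potential

The regularity of $g$ enters through the following lemma.

**Lemma 7.** *There is $v\in C^\infty(X)$ with $\omega_0+dd^cv>0$, $\sup v=0$ and $v\ge-C$, such that in every chart*

$$|M_tg-g|\le C\Big(t^{\gamma-2/n}+t^\gamma\big(\det H(\rho_i+v)\big)^{1/n}\Big)\quad\text{on }\overline{\mathbb B}_2,\quad 0<t\le\tfrac12. \tag{8}$$

*Proof.* In the $i$-th chart, for $x\in\mathbb B_3$ and $j\ge1$, put

$$D_{ij}(x)=\operatorname*{avg}_{|h|<2^{-j}}|g(x+h)+g(x-h)-2g(x)|,\qquad\theta_j=2^{-j(\gamma-2/n)}.$$

By (3), $\|D_{ij}\|_{L^p(\mathbb B_3)}\le C2^{-js}$. By the symmetry of balls,

$$|M_tg-g|\le4^nD_{ij}\qquad(2^{-j-1}<t\le2^{-j}). \tag{9}$$

If $p=\infty$, then $s\ge\gamma-2/n$. So $D_{ij}\le C\theta_j$, and we may take $v=0$.

Let $p<\infty$. For $n<q<p$,

$$\int_{\mathbb B_3}\big(2^{j\gamma}(D_{ij}-\theta_j)_+\big)^q\le2^{j\gamma q}\theta_j^{q-p}\int_{\mathbb B_3}D_{ij}^p\le C2^{-j\delta(q)},$$

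where $\delta(q)=p(s-\gamma)+2(p-q)/n$. Since $\delta(n)=p(\gamma_*-\gamma)>0$, we can fix $q\in(n,p)$ with $\delta(q)>0$.

Choose cutoffs $0\le\chi_i\le1$, compactly supported in $\mathbb B_3$ and equal to $1$ on $\overline{\mathbb B}_2$. The function

$$E_0=\sum_{i,j}2^{j\gamma}\chi_i\,(D_{ij}-\theta_j)_+$$

satisfies $\|E_0\|_{L^q(X)}\le C$. It is continuous: since $g$ is smooth, $D_{ij}=O(4^{-j})$, so only finitely many terms are nonzero.

Choose a smooth $E$ with $E_0+1\le E\le E_0+2$. By (Y), we can solve

$$(\omega_0+dd^cv)^n=cE^n\omega_0^n,\qquad\sup v=0.$$

The normalizing constant satisfies $C^{-1}\le c\le1$. The density is bounded in $L^{q/n}$, so $v\ge-C$ by (K). On $\overline{\mathbb B}_2$ we have $D_{ij}\le\theta_j+2^{-j\gamma}E$ and $E\le C(\det H(\rho_i+v))^{1/n}$. Together with (9), this gives (8). ∎

## 5. Proof of Theorem 1

Take $\Lambda,\beta,L$ from Lemma 6 and $v$ from Lemma 7. For $x\in\overline{\mathbb B}_2$ and small $r$, define

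$$U_i(x,r)=\sum_{k=0}^L\mu_kM_{2^kr}u_i(x),\qquad W_i=U_i-u_i=\sum_{k=0}^L\mu_kw_i(x,2^kr).$$

Since $f$ is bounded in $L^{p/n}$, (K) gives $\|u_i\|_{C^{0,\varepsilon}}\le C$. The gradient of $M_tu_i$ at $x$ is $2n/t$ times the spherical average of $(u_i-u_i(x))\mathbf n$, where $\mathbf n$ is the outer normal. Therefore

$$0<W_i\le Cr^\varepsilon,\qquad r|\nabla_xU_i|\le Cr^\varepsilon. \tag{10}$$

We fix three constants, in this order.

* Choose $T>0$ with $e^{3T}>2C_0^3$, and put $\tau(z)=-T|z|^2$ in each chart.
* Choose $B\ge1$ with $H(\tau+B\rho_i)\ge I+H\rho_i$ on $\overline{\mathbb B}_2$ for all $i$.
* Choose $r_0>0$ with $2^{L+2}C_0r_0\le1$ and $BW_i\le\log2$ for $r\le r_0$.

Let $\kappa\ge1$ be a constant to be chosen. On $\overline{\mathbb B}_2\times(0,r_0]$, set

$$P_i=r^{-\gamma}W_i\,e^{\tau-B(U_i-\rho_i)}=r^{-\gamma}W_i\,e^{\tau-B\varphi-BW_i},\qquad Q_i=P_i+\kappa v.$$

Since $\varphi$ is smooth and $\gamma<2$, $P_i\to0$ uniformly as $r\to0$. Also $v\le0$, and $Q_i>0$ where $v=0$. Hence $Q_i(x,r)$ attains its maximum over all $(i,x,r)$.

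**Claim.** *There are $\kappa\ge1$ and $r_1\in(0,r_0/C_0)$, depending only on the data, such that at a maximum point either $P_i\le\kappa$ or $r\ge r_1$.*

The claim implies the theorem. In either case $\max Q_i\le C$. Since $v$ is bounded, $P_i\le C$ everywhere, and so

$$\mu_0w_i(x,r)\le W_i(x,r)\le Cr^\gamma\qquad(r\le r_0).$$

For $r_0\le r\le1$, the bound $w_i\le Cr^\gamma$ follows from the bound on $u_i$. Lemma 4 now gives the estimate.

To prove the claim, suppose that $P_i>\kappa$ and $r<r_1$ at a maximum point $(i,x,r)$. We will construct matrices satisfying (I) and (II). Below, constants $C$ are independent of $\kappa$ and $r_1$, and $o(1)$ denotes a quantity bounded in absolute value by $Cr^\varepsilon$.

### Step 1. The maximum is interior

Suppose that $x\in\partial\mathbb B_2$. Choose a chart $i'$ in which $x\in\mathbb B_1$. By (6), $W_i(x,r)\le C_0W_{i'}(x,C_0r)$. At $x$, the weight $\tau$ equals $-4T$ in chart $i$ and is at least $-T$ in chart $i'$. Therefore

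$$P_i(x,r)\le2C_0^{1+\gamma}e^{-3T}P_{i'}(x,C_0r)<P_{i'}(x,C_0r).$$

This contradicts maximality, so $x\in\mathbb B_2$.

From now on we drop the index $i$. Quantities without arguments are evaluated at $(x,r)$.

### Step 2. A Hessian inequality

Put $\dot U=r\partial_rU\ge0$. The condition $\partial_rP=0$ gives

$$\frac{\dot U}{\gamma+B\dot U}=W,\qquad\frac{\gamma}{\gamma+B\dot U}=1-BW. \tag{11}$$

Since $\gamma+B\dot U>0$, the implicit function theorem gives a smooth function $\sigma$ near $x$ with $\sigma(x)=\log r$ and

$$\gamma\sigma(y)+B\,U(y,e^{\sigma(y)})=\tau(y)+B\rho(y)+\text{const}. \tag{12}$$

Differentiating once gives $(\gamma+B\dot U)\nabla\sigma=\nabla(\tau+B\rho)-B\nabla_xU$. By (10),

$$r|\nabla\sigma(x)|=o(1). \tag{13}$$

Put $\widetilde U(y)=U(y,e^{\sigma(y)})$. Lemma 5, applied to each function $\sigma+k\log2$, gives at $x$

$$H\widetilde U=\sum_k\mu_kA_k+\dot U\,H\sigma,\qquad A_k=\operatorname*{avg}_{|\zeta|<1}J_{k,\zeta}^*\,Hu(x+2^kr\zeta)\,J_{k,\zeta}. \tag{14}$$

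By (13), $\|J_{k,\zeta}-I\|=o(1)$. In particular, the $A_k$ are positive definite if $r_1$ is small.

Equation (12) also gives $\gamma H\sigma=H(\tau+B\rho)-BH\widetilde U$. Substituting this in (14) and using (11), we find

$$H\widetilde U=(1-BW)\sum_k\mu_kA_k+W\,H(\tau+B\rho). \tag{15}$$

By (12), the ratio $P/W$ is constant along the graph $r=e^{\sigma(y)}$. On this graph,

$$Q=\frac{P(x,r)}{W(x,r)}\big(\widetilde U(y)-u(y)\big)+\kappa v(y).$$

This function has a local maximum at $x$. Hence $Hu\ge H\widetilde U+\lambda Hv$, where $\lambda=\kappa W/P$. The assumption $P>\kappa$ and the definition of $P$ give

$$W>\lambda\ge\kappa r^\gamma/C. \tag{16}$$

By (15), (16) and the choice of $B$,

$$Hu(x)\ \ge\ (1-BW)\sum_k\mu_kA_k+W I+\lambda H(\rho+v). \tag{17}$$

All three terms on the right are positive definite, and $1-BW\ge1/4$.

### Step 3. The matrices satisfy (I)

Keep $x$ fixed, and write $W(t)=W(x,t)$. Maximality in $r$, together with (10), gives

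$$W(2r)\le(2^\gamma+o(1))W,\qquad W(r/2)\le(2^{-\gamma}+o(1))W. \tag{18}$$

By (5) and (18),

$$\sum_k\mu_k\nu(2^kr)\le2nW(2r)\le(8n+o(1))W. \tag{19}$$

Since the weights $\mu_k$ are geometric,

$$W(t)-2^{-\beta}W(2t)=\mu_0\big(w(t)-2^{-(L+1)\beta}w(2^{L+1}t)\big).$$

Subtract this identity at $t=r/2$ from the identity at $t=r$. Using (5), the monotonicity of $w$ and (18), we obtain

$$\begin{aligned}\mu_0\nu(r)&\ge\mu_0\big(w(r)-w(r/2)\big)\\&\ge(1+2^{-\beta})W-2^{-\beta}W(2r)-W(r/2)\ \ge\ (\vartheta-o(1))W.\end{aligned} \tag{20}$$

Since $Hu\ge0$ and $J_{k,\zeta}=I+o(1)$, (14) gives

$$4^kr^2\operatorname{tr}A_k=(1+o(1))\,\nu(2^kr).$$

If $r_1$ is small, (19) and (20) therefore imply (I). From (20) we also get

$$\operatorname{tr}A_0\ge W/(Cr^2). \tag{21}$$

### Step 4. The matrices satisfy (II)

Put $V=(\det H(\rho+v)(x))^{1/n}$. We use (17) twice. Its last term gives $\det Hu(x)\ge\lambda^nV^n$. Its first two terms, with (21), give

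$$\det Hu(x)\ge\det\big(\tfrac{\mu_0}4A_0+WI\big)\ge\tfrac{\mu_0}4W^{n-1}\operatorname{tr}A_0\ge\frac{W^n}{Cr^2}.$$

On the other hand, $\det Hu(x)\le Cg(x)^n$ by (2). Hence $Wr^{-2/n}+\lambda V\le Cg(x)$, and (16) yields

$$r^{\gamma-2/n}+r^\gamma V\le\frac C\kappa\,g(x).$$

The left side is the error term in (8). Consequently

$$M_{2^kr}g(x)\ge(1-C/\kappa)\,g(x)\qquad(0\le k\le L). \tag{22}$$

If $r_1$ is small, then $G\ge G(x)-\eta$ on the ball of radius $2^Lr$ about $x$. The concavity of $\det^{1/n}$, together with (2), (14) and (22), gives

$$\begin{aligned}(\det A_k)^{1/n}&\ge\operatorname*{avg}_{|\zeta|<1}|\det J_{k,\zeta}|^{2/n}\big(\det Hu(x+2^kr\zeta)\big)^{1/n}\\&\ge(1-o(1))(1-C/\kappa)\,e^{-\eta/n}\big(\det Hu(x)\big)^{1/n}.\end{aligned}$$

By (17) and (10), $\det Hu(x)\ge(1-o(1))\det\big(\sum_k\mu_kA_k\big)$. Since $\Lambda>e^\eta$, (II) holds once $\kappa$ is large and $r_1$ is small, depending only on the data.

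Steps 3 and 4 contradict Lemma 6. This proves the claim, and Theorem 1. ∎

## 6. Proof of Theorem 3

We use the standard weighted Kähler cone potentials on $\mathbb C^n$. Related anisotropic scalings appear in the counterexamples of Wang [W] and Pliś [P].

### The model

Let $a>1/2$ and $0<b<a$. Put $a_1=a$ and $a_2=\dots=a_n=b$. Define $u(0)=0$, and define $u(z)>0$ for $z\ne0$ by

$$\sum_j|z_j|^2u^{-2a_j}=1.$$

Then $u$ is continuous on $\mathbb C^n$ and smooth away from $0$. It satisfies

$$u(t^{a_1}z_1,\dots,t^{a_n}z_n)=t\,u(z)\quad(t>0),\qquad u(z_1,0,\dots,0)=|z_1|^{1/a}.$$

We claim that, away from $0$, $Hu>0$ and

$$\det Hu=u^{\,n-2a-2(n-1)b}\,(2m)^{-(n+1)},\qquad m=\sum_ja_j|z_j|^2u^{-2a_j}\in[b,a]. \tag{23}$$

By homogeneity, it suffices to check this on $\{u=1\}$, which is the unit sphere. There $\ell=\log u$ is a defining function with $d\ell=d|z|^2/(2m)$. So $H\ell$ restricts to $I/(2m)$ on the complex tangent space.

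The holomorphic vector field $Z=\sum a_jz_j\partial_j$ satisfies $Z\ell\equiv1/2$ on $\mathbb C^n\setminus\{0\}$, so it lies in the kernel of $H\ell$. Take an orthonormal basis of the complex tangent space, followed by $Z$. In this basis $Hu=H\ell+|\partial\ell|^2$ is diagonal, with entries $1/(2m),\dots,1/(2m),1/4$. The determinant of the basis has modulus $m$. This proves the claim. Being continuous, $u$ is plurisubharmonic across $0$.

### Gluing

Choose a small coordinate ball in $X$ and a potential $\rho$ of $\omega_0$ on it, with $\rho(0)=0$ and $\rho\ge c|z|^2$ for some $c>0$. Choose $\epsilon>0$ so that $\epsilon(1+u)<\rho$ on the boundary.

Let $\psi$ be a regularized maximum of $\rho$ and $\epsilon(1+u)$ that equals $\rho$ near the boundary and $\epsilon(1+u)$ near $0$. Extend $\psi-\rho$ by zero, and subtract its supremum to obtain $\varphi$.

The form $\omega_0+dd^c\varphi$ is smooth and positive away from $0$. Its Monge–Ampère measure has no atom at $0$, because $\varphi$ is bounded. Thus $\varphi$ solves (1), with $f$ smooth and positive away from $0$. Near $0$, $f$ is a smooth positive multiple of (23).

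Restricting to the $z_1$-axis shows that $\varphi\notin C^\gamma$ for $\gamma>1/a$. If $a>1$, then $\varphi$ is not Lipschitz.

### Part (1)

Choose $a$ with $\gamma_*<1/a<\gamma$. Near $0$, $g=f^{1/n}$ is a smooth multiple of a weighted homogeneous function of degree

$$d=1-\frac{2a}n-\frac{2(n-1)b}n .$$

Use a dyadic partition of unity $\chi(2^ju)$ to write $g$ as a smooth function plus $\sum_{j\ge j_0}g_j$, where $g_j=\chi(2^ju)\,g$. The support of $g_j$ has volume at most $C2^{-2aj}$, and each derivative costs at most a factor $C2^{aj}$. Hence

$$\|g_j\|_{W^{l,p}}\le C2^{-j(d+2a/p-la)}\qquad(l=0,1,2).$$

By interpolation, $\|g_j\|_{N^s_p}\le C2^{-j(d+2a/p-sa)}$. The exponent

$$d+\frac{2a}p-sa=1-a\gamma_*-\frac{2(n-1)b}n$$

is positive for small $b$. So $g\in N^s_p$, and $g\in W^{1,p}$ when $s=1$.

### Part (2)

Impose $2a+2(n-1)b=n$. For any ratio $b/a\in(0,1)$, this determines $a>1/2$ by

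$$\frac1a=\frac2n+\frac{2(n-1)}n\cdot\frac ba .$$

By (23), $F$ is bounded. Near $0$ it is the sum of a smooth function and a function of oscillation $(n+1)\log(a/b)$.

Take $b/a$ slightly larger than $e^{-\eta/(n+1)}$. Then the oscillation of $F$ at small scales is at most $\eta$, while $1/a<2/n+2e^{-\eta/(n+1)}$. If $n\ge3$ and $\eta$ is large, then $1/a<1$.

Finally, in both parts, a uniform estimate for smooth positive densities would pass to these examples by the approximation in Section 2. Such estimates therefore fail. ∎
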